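\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathsf{D}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
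\newcommand{\kk}{\mathsf{k}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Ginzburg--Landau vortices of bounded index]{Integrality and geodesic limits for Ginzburg--Landau vortices of bounded index in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Riemannian three-manifold we consider critical points of the complex Ginzburg--Landau functional with energy $O(|\log\eps|)$ and bounded Morse index. We show that they concentrate on an \emph{integral} stationary varifold. This answers in dimension three a question of Pigati and Stern, who proved that integrality fails without the index bound. Outside a set of points whose number is at most the index, the limit is moreover a union of smooth geodesics. Both results come from an identity that bounds the second variation from above by the square of a Dirac operator.
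\end{abstract}

\maketitle

\section{Introduction}

\subsection{Singular harmonic maps and the integrality problem}
A map to the circle that winds around a set of codimension two has infinite Dirichlet energy. Since the book of Bethuel, Brezis and H\'elein \cite{BBH94}, the standard relaxation has been the Ginzburg--Landau functional
\begin{equation}\label{eq:GL}
E_\eps(u)=\int_M e_\eps(u),\qquad e_\eps(u)=\frac12|\d u|^2+\frac{(1-|u|^2)^2}{4\eps^2},\qquad u\colon M^n\to\C .
\end{equation}
For critical points of energy $O(|\log\eps|)$, the measures $e_\eps(u_\eps)/(\pi|\log\eps|)$ subconverge to the sum of a smooth density and the weight of a stationary rectifiable $(n-2)$-varifold $V$ \cite{LR01,BBO01,PS23}. Critical points with $V\neq0$ exist on every closed manifold \cite{Ste21}. To regard $V$ as a minimal submanifold one needs at least to know that its density is an integer. This is true for $n=2$ \cite{CM96} and for minimisers \cite{LR99}.

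\medskip

The obstacle is the interaction between different parts of the singular set. For a prescribed singular set, Badran \cite{Bad24} identified this interaction as the term that follows the area in the expansion of three relaxed energies. For two curves in $\R^3$ it is their mutual inductance. When the singular set is free, it need not remain of lower order: two parallel filaments at distance $\eps^\alpha$ interact with energy $2\pi\alpha|\log\eps|$ per unit length. Starting from the helical solutions of \cite{DDMR22}, Pigati and Stern \cite{PS23} showed that for $n\geq3$ the possible densities of $V$ are exactly $\{1\}\cup[2,\infty)$. This failure is one of the reasons for turning to other models, such as the abelian Higgs energy \cite{PS21} or the fractional mass \cite{Ser24}; see the discussion in \cite[\S1.3]{Bad24}.

Solutions found by variational methods have bounded Morse index, and it is asked in \cite[\S1.3]{PS23} whether stability or an index bound restores integrality. This paper has two aims:
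\begin{itemize}
\item to answer that question affirmatively in dimension three;
\item to show that stability also prevents the limit from branching.
\end{itemize}

\subsection{Main results}
Let $(M^3,g)$ be a Riemannian manifold without boundary, not necessarily compact. Let $\eps_k\to0$ and let $u_k$ be critical points of $E_{\eps_k}$ such that
\begin{equation}\label{eq:hyp}
|u_k|\leq1,\qquad \sup_k\frac{E_{\eps_k}(u_k;K)}{|\log\eps_k|}<\infty\ \text{ for compact }K\subset M,\qquad \operatorname{index}(u_k)\leq I .
\end{equation}
The index refers to compactly supported variations, and the first condition is automatic if $M$ is closed. Let $V$ be the limit varifold along any convergent subsequence.

\medskip

\noindent{\bf Theorem A.} The varifold $V$ is integral.

\medskip

By the structure theorem of Allard and Almgren \cite{AA76}, $V$ is then a locally finite geodesic net. Our second result concerns its vertices.

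\medskip

\noindent{\bf Theorem B.} Outside a set of at most $I$ points, $V$ is locally a finite sum of smooth geodesic arcs with integer multiplicities and no interior endpoints. In particular, if $M$ is closed and the $u_k$ are stable, $V$ is a finite sum of closed geodesics with integer multiplicities.

\medskip

These follow from Theorems \ref{thm:flat} and \ref{thm:cone} below. Some comments are in order.
\begin{itemize}
\item There is no restriction on the density or on the signs of the vortices. The geodesics in Theorem B are allowed to cross.
\item The two-parameter min-max construction of \cite{Ste21} gives, on any closed $M^3$, critical points with energy comparable to $|\log\eps|$. They can be chosen of index at most two \cite{Gho93}. If $b_1(M)=0$ the limit has no diffuse part, so every limit is a nontrivial geodesic net with integer multiplicities and at most two junctions.
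\item Theorem B is the counterpart of results of Tonegawa \cite{Ton05} for the planar Allen--Cahn equation and of Badran, Guaraco and Halavati \cite{BGH26} for the self-dual abelian Higgs model. In those models integrality holds for all critical points. The proof in \cite{BGH26} builds on \cite{Bad26} and uses the self-dual structure, which \eqref{eq:GL} does not have.
\item Stable entire solutions in the plane with $|u|\to1$ were recently classified by Liu and Zhao \cite{LZ26}. We do not use any classification of entire solutions.
\end{itemize}
For entire solutions in space we obtain a quantisation result.

\medskip

\noindent{\bf Corollary C.} Let $u\colon\R^3\to\C$ be a critical point of $E_1$ of finite index, with $|u|\leq1$ and $E_1(u;B_R)=O(R\log R)$. Then $E_1(u;B_R)/(\pi R\log R)$ converges to an integer as $R\to\infty$. If $u$ is stable, this integer is even.

\subsection{A Dirac operator for the second variation: method and outlook}
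Non-integer densities come from tight clusters of nearly parallel filaments. The interaction energy of such a cluster is a harmonic function of the positions, so one expects to lower it by displacing one filament over a long distance. However, the filaments may collide or reconnect, and nothing is known about the solution where they do. A displacement of a single filament is therefore only defined on a short stretch.

To continue it we use spinor-valued variations. Theorem \ref{thm:identity} attaches to every solution a skew-adjoint Dirac operator $\DD$, acting on pairs $\Psi=(\phi,\lambda)$, such that in flat space the second variation $Q$ satisfies
\begin{equation}\label{eq:intro}
Q(\phi)\leq\|\DD\Psi\|^2,\qquad Q(x\cdot\phi)\leq\big\||x|\,\DD\Psi\big\|^2+o(1).
\end{equation}
Here $x\cdot$ is Clifford multiplication. Test functions can then be produced by duality, without describing the collisions. Suppose that $u$ is stable and contains a cluster. The first inequality and the interaction force the equation $\DD\Psi=F$ to be solvable in $L^2$ for a nearly pointlike source $F$. The second then makes $x\cdot\phi$ a null direction of $Q$. But $x\cdot\phi$ has a corner, and null directions of a nonnegative second variation cannot.

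The operator $\DD$ is the fermionic operator of a Wess--Zumino model \cite{WZ74}, and is related to the vortex--fermion system of \cite{JR81}. First order factorisations of the Hessian are classical for self-dual vortices, see \cite{GS00}. Averaging the second variation over a family of fields is a familiar device for minimal surfaces, see \cite{Mic84}. The new point here is that the remainder has a sign although the model is not self-dual. Theorem \ref{thm:identity} holds in every dimension. The rest of the argument uses that the singular set is one-dimensional, and we do not settle the integrality question for $n\geq4$.

\subsection{Plan of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} recalls the compactness theory and fixes the local setting.
\item Section \ref{sec:dirac} introduces $\DD$, proves \eqref{eq:intro} and describes the pairs $\Psi$ for which $\Psi$ and $\DD\Psi$ are bounded.
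\item Section \ref{sec:integrality} extracts a cluster from a non-integer density and shows that it cannot be stable. This proves Theorem A.
\item Section \ref{sec:junctions} proves Theorem B and Corollary C.
\end{itemize}

\section{The limit varifold and the second variation}\label{sec:prelim}

\subsection{Compactness}
We omit the index $k$, pass freely to subsequences, and use $o(\cdot)$ for $k\to\infty$. We write $(\cdot,\cdot)$ for the inner product of the target $\R^2=\C$, $u^\perp=iu$, $\Delta=\dv\nabla$, and
\[
L=|\log\eps|,\qquad \sigma=1-|u|^2,\qquad W=\frac{\sigma^2}{4\eps^2},\qquad e=e_\eps(u),\qquad \mu=\frac{e}{\pi L}\operatorname{vol}.
\]
The vorticity set is $\V=\{|u|\leq\frac12\}$, and $r_\V=\dist(\cdot,\V)$. The equation $\Delta u=-\eps^{-2}\sigma u$ implies that $ju=(u^\perp,\d u)$ and $T=e\,g-\d u\otimes\d u$ are divergence free, and that
\begin{equation}\label{eq:sigma}
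-\Delta\sigma+2\eps^{-2}|u|^2\sigma=2|\d u|^2 .
\end{equation}

We use the following results of \cite{LR01,BBO01,BOS05}. They are collected in \cite[Theorem 1.1, \S2.1 and Appendix]{PS23} for smoothly converging metrics and solutions of locally $O(L)$ energy. They hold on compact sets, for radii below a fixed size and for each $\delta\in(0,1)$.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} (Monotonicity.) $E_\eps(u;B_r(x))\leq CLr$ and $\int_0\mathfrak d(x,r)\frac{\d r}{r}\leq CL$, where $\mathfrak d(x,r)=r^{-3}\int_{B_r(x)}|\d u(x'-x)|^2\,\d x'$ in normal coordinates.
\item\label{K2} (Clearing-out.) If $x\in\V$ and $r\geq\eps$, then $E_\eps(u;B_r(x))\geq c\,r\log(r/\eps)$.
\item\label{K3} (Potential bound.) $\int_{B_r(x)}W\leq C_\delta r$ for $r\geq\eps^{1-\delta}$.
\item\label{K4} (Convergence.) $\mu\to\|V\|+\frac1{2\pi}|h|^2\operatorname{vol}$, where $h$ is a harmonic one-form and $V$ is a stationary rectifiable $1$-varifold with density at least $c>0$. The sets $\V$ converge to $\spt V$. If $h=0$, then $T/(\pi L)\to\tau\otimes\tau\,\|V\|$, where $\tau$ is the unit tangent.
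\end{enumerate}
By \ref{K1} and \ref{K2}, $\{r_\V\leq r\}$ has locally volume at most $C_\delta r^2$ when $r\geq\eps^{1-\delta}$. By \ref{K1}, we may apply \ref{K4} on all of $\R^3$ to blow-ups at any scale $r\to0$ with $r\geq\eps^{1-\delta}$. The limit then has linear growth, so that $h=0$.

\subsection{The local setting}
We write $x=(y,z)\in\R\times\R^2$, and denote discs in the $z$-plane by $D_r$.

\begin{definition}
A sequence of nonconstant \emph{stable} solutions with $|u|\leq1$ is \emph{admissible} if it is defined on balls exhausting $\R^3$, the metrics converge smoothly to the Euclidean metric $g_0$, and $\mu\to\|V\|$ as in \ref{K4} with $h=0$. We write $\kappa$ for the $C^3$ norm of $g-g_0$ on the fixed ball under consideration. The sequence is \emph{nearly Euclidean} if $\kappa=O(\eps^c)$ for some $c>0$.
\end{definition}

From now on sequences are admissible. For a compactly supported $\chi(z)\geq0$, the equation $\dv T=0$ gives
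\begin{equation}\label{eq:flux}
T_\chi(y)\coloneqq\int\chi\,(e-|\partial_yu|^2)\,\d z,\qquad T_\chi'(y)=-\int(\partial_yu,\nabla_zu)\cdot\nabla\chi\,\d z .
\end{equation}
For $g\ne g_0$ both right-hand sides are corrected by $O(\kappa)\int(\chi+|\nabla\chi|)e\,\d z$.

\begin{lemma}\label{lem:pointwise}
On fixed balls, $\eps^2|\d u|^2+\eps|\d\sigma|\leq C\sigma$. If $\eps^{1-\delta}\leq r\leq\min\{1,r_\V(x)\}$, then on $B_{r/2}(x)$
\begin{equation}\label{eq:free}
r^2\big(|\d u|^2+\eps^{-2}\sigma\big)\leq C\Big(1+\frac1r\int_{B_r(x)}|ju|^2\Big)\leq CL .
\end{equation}
\begin{proof}
Rescale so that $\eps=1$. Since $\sigma\geq0$, equation \eqref{eq:sigma} and Green's formula give $\sigma(x)\geq c\int_{B_1(x)}|\d u|^2$. Since $\Delta|\d u|^2\geq-C|\d u|^2$, this integral controls $|\d u(x)|^2$. Hence $|\Delta\sigma|\leq C\sigma$, and the Harnack and gradient estimates give $|\d\sigma|\leq C\sigma$.

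For \eqref{eq:free}, rescale so that $r=1$ and write $u=|u|e^{i\xi}$. Then
\[
\dv(|u|^2\nabla\xi)=0,\qquad \big(-\eps^2\Delta+|u|+|u|^2\big)(1-|u|)=\eps^2|u||\nabla\xi|^2 .
\]
De Giorgi's theorem gives $[\xi]_{C^\alpha}\leq C\sqrt L$ for some $\alpha>0$. Hence $\eps|\nabla\xi|\leq C\sqrt L\eps^\alpha$, and $\sigma\leq CL\eps^{2\alpha}$ by the maximum principle. Now $|u|^2$ is uniformly close to $1$, so the same argument applies with $\alpha=3/4$. This gives $|\d\sigma|\leq C\sigma/\eps\leq1$. Schauder estimates and one more use of the maximum principle give \eqref{eq:free}.
\end{proof}
\end{lemma}

Fix a smooth function $m$ with $m(t)=1/t$ for $t\geq1/4$, and let $\omega=\d(m(|u|^2)ju)$. This closed two-form is supported in $\V$. Its integral over a disc whose boundary avoids $\V$ is $2\pi$ times the degree. By Lemma \ref{lem:pointwise},
\begin{equation}\label{eq:omega}
|\omega|\leq CW,\qquad \d(ju)=\omega+\d b\quad\text{with}\quad|b|\leq C\sigma|\d u|\leq C\sqrt W .
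\end{equation}

\subsection{The second variation}
All $L^2$ products are real and are \emph{normalised by the factor $1/L$}. Thus $\|f\|^2=\la f,f\ra=L^{-1}\int|f|^2$, and $\|f\|_A$ is the same norm on a set $A$. The second variation is
\[
Q(\phi)=\la\LL\phi,\phi\ra=\|\nabla\phi\|^2-\eps^{-2}\|\sqrt\sigma\,\phi\|^2+2\eps^{-2}\|(u,\phi)\|^2 .
\]
For $\phi$ with values in $\R^2\otimes\R^N$ we sum over the $N$ components. Then $Q\geq0$, so $Q$ satisfies the Cauchy--Schwarz inequality. We set $\|\phi\|_Q^2=Q(\phi)+\|\phi\|^2$. This norm is far weaker than the $H^1$ norm, but it still controls first order pairings.

\begin{lemma}\label{lem:Q}
Let $\phi,\phi'$ be supported in a fixed ball, let $f$ be Lipschitz, and let $P$ be a field of $N\times N$ matrices. Then
\begin{gather}
Q(f\phi)=Q(\phi,f^2\phi)+\big\||\nabla f|\phi\big\|^2\leq4\sup f^2\,Q(\phi)+2\big\||\nabla f|\phi\big\|^2,\label{eq:IMS}\\
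|\la P\partial_j\phi,\phi'\ra|\leq C\|P\|_{C^1}\|\phi\|_Q\|\phi'\|_Q .\label{eq:momentum}
\end{gather}
\begin{proof}
The identity in \eqref{eq:IMS} follows by expanding. For the inequality, add the same identity for $(4\sup f^2-f^2)^{1/2}$ and use $Q\geq0$. For \eqref{eq:momentum}, take $\phi''=g_{jl}P^*\phi'$ in
\[
2\la\nabla x_l\cdot\nabla\phi,\phi''\ra=Q(\phi,x_l\phi'')-Q(x_l\phi,\phi'')-\la(\Delta x_l)\phi,\phi''\ra,
\]
sum over $l$, and apply Cauchy--Schwarz and \eqref{eq:IMS}.
\end{proof}
\end{lemma}

\section{The operator $\DD$}\label{sec:dirac}

\subsection{The basic identity}
Let $S$ be the spinor bundle. We take Clifford multiplication to be self-adjoint, with $v\cdot v\cdot=|v|^2$. The Dirac operator $\D=\sum e_j\cdot\nabla_j$ is then skew-adjoint, and $\|\D s\|^2=\|\nabla s\|^2+\frac14\la\operatorname{Scal}s,s\ra$ by Lichnerowicz's formula \cite{LM89}.

We consider pairs $\Psi=(\phi,\lambda)$ of sections of $\R^2\otimes_\R S$ and $S$, with $|\Psi|^2=|\phi|^2+\frac12|\lambda|^2$. Vectors act by $v\cdot\Psi=(v\cdot\phi,-v\cdot\lambda)$. Define
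\[
\DD\Psi=\big(\D\phi-\eps^{-1}u\lambda,\ \ 2\eps^{-1}(u,\phi)-\D\lambda\big).
\]
This operator is elliptic and skew-adjoint, and $\DD(f\Psi)=f\DD\Psi+\d f\cdot\Psi$. To a spinor field $\psi$ we associate
\[
\Psi[\psi]=(\d u\cdot\psi,\,-\eps^{-1}\sigma\psi).
\]
The components of $\d u\cdot\psi$ are inner variations of $u$. The equation for $u$ and $\d\sigma=-2(u,\d u)$ give
\begin{equation}\label{eq:explicit}
|\Psi[\psi]|^2=2e|\psi|^2,\qquad \DD\Psi[\psi]=\Big(\sum e_j\cdot\d u\cdot\nabla_j\psi,\ \eps^{-1}\sigma\D\psi\Big).
\end{equation}
By the strong maximum principle $\sigma>0$. So for a general $\Psi$ we can, and always will, write
\[
\psi=-\eps\lambda/\sigma,\qquad \tilde\phi=\phi-\d u\cdot\psi,\qquad N(\Psi)=\eps^{-2}\|\sqrt\sigma\,\tilde\phi\|^2+2\|\sqrt W\,\nabla\psi\|^2 .
\]
Note that $|\lambda|^2=4W|\psi|^2$.

\begin{theorem}\label{thm:identity}
Let $u$ be a critical point of $E_\eps$ with $|u|<1$ on a spin manifold of any dimension. Let $Q^\nabla$ be the form $Q$ computed with the spin connection. For every compactly supported $\Psi\in H^1$,
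\[
\|\DD\Psi\|^2=Q^\nabla(\phi)+N(\Psi)+\tfrac14\la\operatorname{Scal}\Psi,\Psi\ra .
\]
\begin{proof}
The mixed terms of $\|\DD\Psi\|^2$ are $-2\eps^{-1}\la(u,\D\phi),\lambda\ra-2\eps^{-1}\la(u,\phi),\D\lambda\ra$. After an integration by parts they sum to $2\eps^{-1}\la\phi,\d u\cdot\lambda\ra$. Hence
\[
\|\DD\Psi\|^2-Q^\nabla(\phi)-\tfrac14\la\operatorname{Scal}\Psi,\Psi\ra
=\eps^{-2}\|\sqrt\sigma\phi\|^2-2\eps^{-2}\la\sigma\phi,\d u\cdot\psi\ra+\eps^{-2}\big\||u|\lambda\big\|^2+\tfrac12\|\nabla\lambda\|^2 .
\]
Test \eqref{eq:sigma} with $\sigma|\psi|^2$. Since $|\d u\cdot\psi|=|\d u||\psi|$, this gives
\begin{equation}\label{eq:ground}
\eps^{-2}\big\||u|\lambda\big\|^2+\tfrac12\|\nabla\lambda\|^2=\eps^{-2}\|\sqrt\sigma\,\d u\cdot\psi\|^2+2\|\sqrt W\nabla\psi\|^2 ,
\end{equation}
which completes the square.
\end{proof}
\end{theorem}

We return to admissible sequences. We trivialise $S=\C^2$ using the frame $e_j=g^{-1/2}\partial_j$, so that vectors of $\R^3$ act by the Pauli matrices. By \eqref{eq:momentum}, $Q^\nabla(\phi)=Q(\phi)+O(\kappa)\|\phi\|_Q^2$. Put $\|\Psi\|_1=\|\Psi\|+\|\DD\Psi\|$. A sequence $\Psi\in H^1$ is called \emph{bounded} if it is supported in a fixed ball and $\|\Psi\|_1\leq C$. For such sequences,
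\begin{equation}\label{eq:main}
Q(\phi)+N(\Psi)=\|\DD\Psi\|^2+o(1),
\end{equation}
and both terms on the left are nonnegative. The second component of $\DD\Psi$ equals $2\eps^{-1}(u,\tilde\phi)+\eps^{-1}\sigma\D\psi$. Therefore
\begin{equation}\label{eq:tilde}
\|(u,\tilde\phi)\|+\|\sqrt\sigma\,\tilde\phi\|\leq C\eps\|\Psi\|_1 .
\end{equation}

\begin{remark}\label{rem:metric}
For a cut-off $\beta$ and a constant unit spinor $s$, the map $\beta\,\d u(e_j)$ is a component of $\Psi[\beta s]$. So $\|\beta\partial_ju\|_Q\leq C\|\beta\|_{C^1}$. We shall use the Euclidean formulae
\begin{equation}\label{eq:comm}
\LL\partial_ju=0,\qquad Q(\beta\partial_ju)=\big\||\nabla\beta|\partial_ju\big\|^2,\qquad \LL(x\cdot\phi)=x\cdot\LL\phi-2\D\phi .
\end{equation}
For $g\neq g_0$ the first and last hold up to first order operators with $O(\kappa)$ coefficients, applied to $\d u$ and $\phi$. By \eqref{eq:momentum}, these contribute at most $\kappa$ times a power of the $C^2$ norms of the cut-offs. Whenever we use \eqref{eq:comm}, either the cut-offs are fixed, or their norms are bounded by a power of $L$ and the sequence is nearly Euclidean. Such errors, and pointwise ones of relative size $O(\kappa)$, are included in $o(1)$ without comment.
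\end{remark}

\begin{lemma}\label{lem:dual}
Let $F\in L^2(B_R)$ satisfy $|\la F,\Xi\ra|\leq a\|\DD\Xi\|+a'\|\Xi\|$ for all $\Xi\in C_c^\infty(B_R)$. Then there is $\Theta\in H^1_{\rm loc}(B_R)$ with $\|\Theta\|\leq a$ and $\|\DD\Theta-F\|\leq a'$.
\begin{proof}
Extend $(\DD\Xi,\Xi)\mapsto\la F,\Xi\ra$ to $L^2\times L^2$ by the Hahn--Banach theorem, and use skew-adjointness and elliptic regularity.
\end{proof}
\end{lemma}

\subsection{Multiplication by $x$}
We first show that $\lambda$ is negligible. This is a weighted version of \ref{K3}.

\begin{lemma}\label{lem:lambda}
For $\Psi$ supported in a fixed ball, $\|\lambda\|^2\leq CL^{-1}\|\Psi\|^2+\eps^{1/2}N(\Psi)$.
\begin{proof}
Let $U=\{\sigma\geq1/L\}$. By \eqref{eq:free}, $r_\V\leq\eps^{7/8}$ on $U$. By \ref{K2}, it follows that $\mu(B_s(x))\geq cs$ for $x\in U$ and $s\geq2\eps^{7/8}$.

Let $w\geq0$ be a weight. Let $\Phi$ be nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $J(x_0,s)=s^{-1}\int we\,\Phi(|x-x_0|/s)$. Test $\dv T=0$ with $w\,\Phi(|x-x_0|/s)(x-x_0)$ in normal coordinates. Since $\operatorname{tr}T=e+2W$, we get
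\[
s\,\partial_sJ\geq\frac2s\int_{B_s(x_0)}Ww-C\int_{B_{2s}(x_0)}e\,(w+|\nabla w|).
\]
Let $B$ be a ball of radius $r=\eps^{3/4}$. Integrate in $\d s/s$ over $[2\eps^{7/8},r]$ and in $\d\mu(x_0)$ over $2B$. With \ref{K1} this gives
\begin{equation}\label{eq:weighted}
L\int_{B\cap U}Ww\leq C\int_{4B}e\,(w+r|\nabla w|).
\end{equation}

Now rescale so that $\eps=1$ and $B$ has radius $R=\eps^{-1/4}$. Put
\[
a^2=\int_{4B}|\Psi|^2,\qquad n^2=\int_{4B}\sigma|\tilde\phi|^2+\sigma^2|\nabla\psi|^2 .
\]
By Lemma \ref{lem:pointwise}, $\sigma\geq c/L$ on unit balls centred in $B\cap U$. So the mean of $|\psi|$ on each of them is at most $A=CLa$, and Poincar\'e's inequality gives $\int_{B\cap U}(|\psi|-A)_+^2\leq CL^2n^2$.

Take $w=\min\{|\psi|,A\}^2$. We have $e\leq C\sigma$ and $|\d u|\sqrt w\leq|\phi|+|\tilde\phi|$. Therefore
\[
e|\nabla w|\leq CA\sigma|\nabla\psi|,\qquad |\d u|^2w\leq|\phi|^2+CA\sqrt\sigma|\tilde\phi|,\qquad Ww\leq|\lambda|^2 .
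\]
Inserting these in \eqref{eq:weighted},
\[
\int_{B\cap U}|\lambda|^2\leq CL^{-1}a^2+CR^{5/2}an+CL^2n^2\leq CL^{-1}a^2+CL^2R^5n^2 .
\]
We scale back and sum over a covering, which gives $\|\lambda\|_U^2\leq CL^{-1}\|\Psi\|^2+CL^2\eps^{3/4}N(\Psi)$.

Finally, $\sigma|\d u\cdot\psi|^2$ is at most $C|\lambda|^2$ on $U$, and at most $2L^{-1}|\phi|^2+2\sigma|\tilde\phi|^2$ outside $U$. So \eqref{eq:ground} bounds $\lambda$ on the complement of $U$ in the same way.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop:conformal}
Let $\Psi,\Psi'$ be bounded, and let $P$ be a fixed smooth field of endomorphisms of $S$. Writing $\DD\Psi=(F_1,F_2)$, we have
\begin{gather}
\la\D\phi,P\phi'\ra=\la F_1,P\phi'\ra+o(1),\label{eq:massless}\\
Q(x\cdot\phi)\leq\big\||x|\,\DD\Psi\big\|^2+o(1).\label{eq:conformal}
\end{gather}
\begin{proof}
The two pairings in \eqref{eq:massless} differ by $\eps^{-1}\la\lambda,P(u,\phi')\ra=\frac12\la\lambda,P(F_2'+\D\lambda')\ra$. For any smooth matrix field $P'$, an integration by parts gives
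\[
\la\lambda,P'\partial_j\lambda'\ra=2\la W\psi,P'\partial_j\psi'\ra-2\la W\partial_j\psi,P'\psi'\ra+O(\|\lambda\|\|\lambda'\|).
\]
All these terms tend to zero, because $N$ is bounded and $\lambda,\lambda'\to0$ by Lemma \ref{lem:lambda}.

Next, by \eqref{eq:comm} and \eqref{eq:IMS},
\[
Q(x\cdot\phi)=Q(\phi,|x|^2\phi)-2\la\D\phi,x\cdot\phi\ra+o(1)=Q(|x|\phi)-\|\phi\|^2-2\la\D\phi,x\cdot\phi\ra+o(1).
\]
Applying \eqref{eq:main} to $|x|\Psi$, we find
\[
Q(|x|\phi)\leq\big\||x|\DD\Psi\big\|^2+\|\phi\|^2+2\la F_1,x\cdot\phi\ra+o(1).
\]
Now \eqref{eq:conformal} follows from \eqref{eq:massless}.
\end{proof}
\end{proposition}

\subsection{The field generated by the vortices}
Let $\kk$ be the fundamental solution of the Euclidean Dirac operator, so that $|\kk(x)|\leq|x|^{-2}$. We write $\omega\cdot=\sum_{j<l}\omega_{jl}\,e_j\cdot e_l\cdot$.

\begin{lemma}\label{lem:BS}
Let $\Psi$ be supported in a fixed ball, and let $G=(u^\perp,\phi)$. For every set $A$,
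\begin{equation}\label{eq:phase}
\|\phi-u^\perp G\|_A\leq C\|\lambda\|_A+C\eps\|\Psi\|_1 .
\end{equation}
Moreover $G=\kk*(\omega\cdot\psi)+G_1+G_2$, where
\[
\|G_1\|\leq C(L^{-1/2}+\kappa)\|\Psi\|_1,\qquad \|G_2\|_A\leq C|A|^{1/3}\|\Psi\|_1 .
\]
\begin{proof}
We have $\phi-u^\perp G=u(u,\phi)+\sigma\phi$. By Lemma \ref{lem:pointwise}, this is at most $C|\lambda|+|(u,\tilde\phi)|+\sigma|\tilde\phi|$. So \eqref{eq:phase} follows from \eqref{eq:tilde}.

Since $2(\partial_ju^\perp,\partial_lu)=(\d ju)_{jl}$, we have
\[
\D G=(u^\perp,F_1)+\d(ju)\cdot\psi+\sum e_j\cdot(\nabla_ju^\perp,\tilde\phi).
\]
By \eqref{eq:omega}, it follows that $G=\kk*(\omega\cdot\psi+\partial_jf^j+f)$, where
\begin{equation}\label{eq:ff}
|f^j|\leq C\big(|b||\psi|+\kappa|\Psi|\big),\qquad |f|\leq C\big(|\DD\Psi|+|\d u||\tilde\phi|+\sqrt W|\nabla\psi|+\kappa|\Psi|\big).
\end{equation}
Set $G_1=\partial_j\kk*f^j$ and $G_2=\kk*f$. The bounds follow from Lemma \ref{lem:lambda}, the $L^2$ boundedness of $\partial_j\kk*$, and the boundedness of $\kk*\colon L^2\to L^6$.
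\end{proof}
\end{lemma}

We write $\vartheta=(z_1\d z_2-z_2\d z_1)/|z|^2$, and $\vartheta_\eps$ for $\vartheta$ set to zero on $D_\eps$.

\begin{corollary}\label{cor:field}
On fixed balls the following hold.
\begin{enumerate}
\item $\int_{\{r_\V\geq r\}}e\leq C\log(1/r)+o(L)$ for $\eps^{1/2}\leq r\leq1$.
\item If the sequence is nearly Euclidean, then $|\d u|^2+\eps^{-2}\sigma\leq C_\delta r_\V^{-2}$ wherever $\eps^{1-\delta}\leq r_\V\leq1/L$.
\item Suppose in addition that $\eps^{1-\delta}\leq\rho\leq L^{-2}$, and that $\int_{B_{R\rho}(x_k)}|\partial_yu|^2=o(\rho L)$ for every $R$. Dilate by $1/\rho$ about $x_k$. Then $\V$ subconverges to finitely many lines $\{z=b_i\}$, and
\[
\omega\to2\pi\sum n_i\delta_{b_i}\,\d z_1\wedge\d z_2,\qquad ju\to\sum n_i\vartheta(z-b_i),\qquad\sum|n_i|\leq C_\delta .
\]
The second convergence is locally uniform away from the lines.
\end{enumerate}
\begin{proof}
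Apply Lemma \ref{lem:BS} to $\Psi[\beta s]$, where $\beta=1$ on a larger ball. There $G=ju\cdot s$. By \ref{K3}, the term $\kk*(\omega\cdot\beta s)$ is at most $C_\delta/r_\V$ where $r_\V\geq\eps^{1-\delta}$. All but $o(L)$ of the energy lies in a set of vanishing volume. So (1) follows from the volume bound for $\{r_\V\leq r\}$.

For (2), note that \eqref{eq:ff} gives $\int_{B_t}|f^j|^2\leq C_\delta t$ for $t\geq\eps^{1-\delta}$, and $|f|\leq C(|\nabla\beta|+\kappa)\sqrt e$. Let $r=r_\V(x)$ and split the convolutions dyadically. On $B_{r/2}(x)$ we get $\int|G_1|^2\leq C_\delta r$ and $|G_2|\leq C\sqrt L$. Now use \eqref{eq:free}.

In (3), the limit varifold is tangent to $\partial_y$ by \ref{K4}, so it is a finite union of parallel lines. The dilated forms $\omega$ are closed and have bounded mass, so their limit has constant multiplicity on each line. After dilation, $f^j\to0$ in $L^1_{\rm loc}$, because $\int_{B_t}|b|\leq C\eps\sqrt L\,t$. So $G_1$ and $G_2$ disappear in the limit. Uniform convergence follows from (2) and elliptic estimates.
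\end{proof}
\end{corollary}

We call $y$ a \emph{good slice} in $B_R$, with constant $\Lambda$, if
\begin{equation}\label{eq:good}
\int_{B_R\cap\{|y'-y|<r\}}\big(|\partial_yu|^2+W+e/L\big)\leq\Lambda r\qquad\text{for all }r>0 .
\end{equation}
On such slices the field is two-dimensional.

\begin{lemma}\label{lem:slice}
Let the sequence be nearly Euclidean, and let $Y\subset(-1,1)$ consist of good slices in $B_R$ with a fixed constant. Let $\Psi$ be bounded and supported in $B_{R-1}$, let $\varrho\to0$, and let $t>0$. Then there is $Y'\subset Y$ with $|Y\setminus Y'|\leq t$ such that, uniformly for $y\in Y'$, we have $\int|\omega||\psi|\,\d z\leq C$ and
\[
\int_{D_\varrho}\big(|\phi-u^\perp G_y|^2+|\lambda|^2\big)\d z=o(L),\qquad G_y(z)\coloneqq\frac1{2\pi}\int\omega_{12}(y,z')\,\vartheta_\eps(z-z')\cdot\psi(y,z')\,\d z' .
\]
\begin{proof}
Let $G_0$ be $\kk*(\omega\cdot\psi)$ with the kernel set to zero on $B_\eps$. The removed part has norm at most $C\|\lambda\|$. By Lemma \ref{lem:BS}, $\phi-u^\perp G_0\to0$ in norm on $\{|y|<1,|z|<\varrho\}$. By \ref{K3} and Lemma \ref{lem:lambda}, we have $\int|\omega||\psi|\leq C$ and $\int|\omega||\nabla\psi|\leq C\sqrt L$. So, by the maximal inequality, we can discard a set of measure $t$ and assume that $\int_{D_\varrho}(|\phi-u^\perp G_0|^2+|\lambda|^2)\d z=o(L)$ and
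\begin{equation}\label{eq:maxpsi}
\int_{\{|y'-y|<r\}}|\omega|\big(|\psi|+L^{-1/2}|\nabla\psi|\big)\leq Cr\qquad\text{for all }r>0 .
\end{equation}
It remains to compare $G_0$ and $G_y$.

The function $z\mapsto r^{-2}\int_{B_r(y,z)}|\omega||\psi|$ is at most $C/r$ and has integral at most $Cr$. Summing over dyadic $r$, we get $|G_0|\leq C/\eps$ and $|\{z:|G_0|>a\}|\leq Ca^{-2}$. The same bounds hold for $G_y$. By \eqref{eq:good} and \ref{K2}, the set $\{z:r_\V(y,z)\leq r\}$ has area at most $C_\delta r^2$ for $r\geq\eps^{1-\delta}$. Hence the integral of $|G_0|^2+|G_y|^2$ over $\{r_\V\leq\eps^{1-\delta}\}$ is at most $C\delta L+C_\delta$. Both functions are also at most $C/r_\V$, so the integral over $\{r_\V\geq L^{-2}\}$ is $O(\log L)$.

On the remaining set we claim that $|G_0-G_y|=o(1/r_\V)$ uniformly. To see this, dilate by $1/r_\V$ about any sequence of such points. By Corollary \ref{cor:field}(3) and \eqref{eq:maxpsi}, the forms $\omega\otimes\psi$ converge to a closed form supported on finitely many parallel lines. By Stokes' theorem and \eqref{eq:maxpsi}, its multiplicities are the limits of the fluxes of $\omega\otimes\psi$ through the slice $y$. For such a form the three- and two-dimensional convolutions agree. The tails of the convolutions are uniformly small by \eqref{eq:maxpsi}. This proves the claim. The remaining set thus contributes $o(L)$, and $\delta$ is arbitrary.
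\end{proof}
\end{lemma}

We combine the lemma with an elementary fact. If a measure of bounded mass, supported in a disc of radius $\eps^{1-o(1)}$, is moved to the centre, then its convolution with $\vartheta_\eps$ changes by $o(\sqrt L)$ in $L^2(\d z)$.

\section{Integrality}\label{sec:integrality}

\begin{theorem}\label{thm:flat}
If the limit of an admissible sequence is, in $B_5$, the axis $\{z=0\}$ with density $\theta$, then $\theta\in\N$.
\end{theorem}

\subsection{Reduction to bounded tilt}
By \ref{K4}, $\int_{B_4}|\partial_yu|^2=o(L)$. So by \eqref{eq:flux}, for a fixed cut-off $\chi$ equal to $1$ near $0$,
\begin{equation}\label{eq:const}
T_\chi(y)=\pi\theta L+o(L)\qquad\text{uniformly for }|y|\leq2 .
\end{equation}

\begin{lemma}\label{lem:reduction}
It suffices to prove Theorem \ref{thm:flat} for nearly Euclidean sequences such that $\int_{B_4}|\partial_yu|^2\leq C$.
\begin{proof}
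Fix $\delta<1/6$. By \ref{K1} there is $r\in[\eps^{2\delta},\eps^\delta]$ with $\int_{B_3}\mathfrak d(x,r)\,\d\mu\leq C/\delta$. By Corollary \ref{cor:field}(1) and Chebyshev's inequality, there is a slab $\Sigma=\{|y-y_0|<r,|z|<1\}$ such that
\[
\int_\Sigma\mathfrak d(x,r)\,\d\mu\leq\frac{Cr}\delta,\qquad\int_\Sigma|\partial_yu|^2=o(rL),\qquad\int_{\Sigma\cap\{r_\V\geq\eps^{3\delta}\}}e\leq C\delta rL .
\]
By \eqref{eq:const} and \ref{K2}, boundedly many balls of radius $r$ cover $\V\cap\Sigma\cap\{|y-y_0|<3r/4\}$. Dilate by $1/r$ about their centres. Inside the slab the limits consist of finitely many segments parallel to the axis, with densities $\theta_i$. Since $\log(r/\eps)\geq(1-2\delta)L$, formula \eqref{eq:const} gives $\theta=\sum\theta_i+O(\delta)$.

For each segment, we can choose points $x_k,x_k'$ of the dilated picture at which $\mathfrak d(\cdot,1)$ is bounded, and which converge to distinct nearby points of the segment. Subtracting the two radial fields, we see that $\int_{B_{1/2}(x_k)}|\d u(x_k-x_k')|^2$ is bounded. After a rotation and a fixed dilation, we obtain a sequence as in the statement, with density $\theta_i$. So the $\theta_i$ are integers, and we let $\delta\to0$.
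\end{proof}
\end{lemma}

\subsection{Finding a cluster}

\begin{proposition}\label{prop:cluster}
Suppose that $\theta\notin\N$ for a sequence as in Lemma \ref{lem:reduction}. Then there is $C_0$ with the following property. For every $\varkappa\in(0,\frac1{20})$ there are a nearly Euclidean admissible sequence, numbers $\rho$ with $\rho\sqrt L$ converging to a positive limit, nonzero integers $d_1,\dots,d_q$ with $q\geq2$, points $a_1=0,a_2,\dots,a_q\in\R^2$ with $|a_2|=\rho\leq|a_i-a_j|\leq C\rho$ for $i\neq j$, and $t_0>0$, such that:
\begin{enumerate}[label=\rm(C\arabic*)]
\item\label{C1} $\V\cap B_3$ lies in the tubes $\{|z-a_i|\leq\varkappa\rho\}$, apart from a set on which $|z|/\rho\to\infty$ uniformly. The degree around the $i$-th tube is $d_i$.
\item\label{C2} We have $|\d u|^2+\eps^{-2}\sigma\leq C\rho^{-2}$ where $|y|\leq2$ and $\rho/10\leq|z-a_i|\leq\rho/2$. The conclusion of Corollary \ref{cor:field}(3) holds at scale $\rho$ about any points $(y_k,0)$ with $|y_k|\leq2$, and $\sum|n_i|\leq C_0$.
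\item\label{C3} There is a set $Y$, with measure at least $t_0$ in each of $(-1,-t_0)$ and $(t_0,1)$, of slices that are good in every fixed ball with a uniform constant. On these slices the part of $\V$ in each tube has diameter at most $\eps^{1-o(1)}$.
\end{enumerate}
\begin{proof}
{\bf Step 1} (Energy of a slice). For large $\Lambda$, the good slices in $B_4$ have measure at least $3/2$ in $(-1,1)$. On each of them $\int W\d z\leq\Lambda$ and $|\d u|\leq C/\eps$. So the slice $\V_y$ of $\V$ in $D_2$ is covered by boundedly many disjoint discs of radius at most $C\eps$, with centres $z_j\in\V_y$ and bounded degrees $n_j$.

Choose $\varrho\geq1/L$ with $\varrho\to0$ such that the energy in $\{|z|\geq\varrho\}$ is $o(L)$. Apply Lemma \ref{lem:slice} to $\Psi[\beta s]$. We get a set $Y_0$ of good slices, with $|Y_0|\geq1$, on which
\begin{equation}\label{eq:slicedu}
\int_{D_2}\Big|\d u-u^\perp\sum n_j\vartheta_\eps(z-z_j)\Big|^2\d z=o(L).
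\end{equation}
Together with \eqref{eq:const}, this gives the energy identity of \cite[\S1.3]{PS23}:
\[
\theta=\sum_{i,j}n_in_j(1-\alpha_{ij})+o(1),\qquad \alpha_{ij}=\frac1L\log\max\Big\{1,\frac{|z_i-z_j|}\eps\Big\}.
\]
Since $\theta\notin\N$, there is $\delta_0>0$ such that every slice in $Y_0$ has some $\alpha_{ij}\in[\delta_0,1-\delta_0]$.

\medskip

{\bf Step 2} (A height bound). We claim that for each $\delta>0$ there is $K$ such that, for $y\in Y_0$ and $(y',z')\in\V\cap B_2$,
\begin{equation}\label{eq:height}
\dist(z',\V_y)\leq3s,\qquad s\coloneqq KL^{-1/2}|y'-y|+\eps^{1-\delta}.
\end{equation}
Let $\chi$ be a cut-off between $D_s(z')$ and $D_{2s}(z')$. Put $r=|y'-y|+s$, so that $r/s\leq\sqrt L/K+1$. By \ref{K2} and \eqref{eq:good}, the mean of $T_\chi$ over $(y'-s,y'+s)$ is at least $c\delta L-C\sqrt L$. By \eqref{eq:flux}, \eqref{eq:good} and Cauchy--Schwarz, $T_\chi$ varies by at most $C\sqrt L\,r/s$ on $(y-r,y+r)$. For $K$ large we obtain
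\begin{equation}\label{eq:lower}
\int_{D_{2s}(z')}e(y,z)\,\d z\geq c\delta L/2 .
\end{equation}
By \eqref{eq:slicedu}, this is impossible unless $D_{3s}(z')$ meets $\V_y$.

\medskip

{\bf Step 3} (Choice of the scale). There are boundedly many $\alpha_{ij}$, and we may assume that their distributions over $Y_0$ converge. So there are $\delta_1\in(0,\delta_0]$ and $\delta_k'\to0$ such that, on half of $Y_0$, no $\alpha_{ij}$ lies in $(\delta_k',\delta_1)$. On these slices $\V_y$ splits into groups of diameter at most $\eps^{1-o(1)}$, at mutual distance at least $\frac12\eps^{1-\delta_1}$. Let $Y_1$ be a subset, of measure bounded below, on which the number of groups is constant.

Consider the points of $Y_1$ that are endpoints of an interval of length at most $1$ in which $Y_1$ has density less than $2t_0$. By a covering argument, they have measure at most $Ct_0$. For small $t_0$ we can therefore pick $y_0\in Y_1$ that is not such a point.

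Choose a point in each group of $\V_{y_0}$, and let $\rho_0$ be the least distance between these points. By Step 1, $\frac12\eps^{1-\delta_1}\leq\rho_0\leq2\eps^{\delta_0}$. Take $K$ from Step 2 with $\delta=\delta_1/2$, and put $\ell=\varkappa\rho_0\sqrt L/(10K)$. By \eqref{eq:height}, over $|y-y_0|\leq3\ell$ the set $\V$ stays in the tubes of radius $\varkappa\rho_0$ about the chosen points. For $y\in Y_1$ with $|y-y_0|\leq\ell$, we apply \eqref{eq:height} with $y'=y_0$ and see that every tube meets $\V_y$. So each tube contains exactly one group of $\V_y$. Each group has nonzero degree, by \eqref{eq:slicedu} and \eqref{eq:lower} with $y'=y$.

Now keep only the chosen points within $O(\rho_0)$ of a closest pair, and dilate by $1/\ell$ about one point of that pair. The new value of $L$ is comparable to the old one, so \ref{C1} and \ref{C3} hold with $\rho=\rho_0/\ell$. Property \ref{C2} follows from Corollary \ref{cor:field}, applied before the dilation with $\delta=\delta_1/2$. Its hypothesis holds because the integral of $|\partial_yu|^2$ over $|y-y_0|\leq3\ell$ is $O(\ell)=o(\rho_0L)$. The constant $C_0$ does not depend on $\varkappa$.
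\end{proof}
\end{proposition}

We now work with the sequence of Proposition \ref{prop:cluster}. Let $\chi_i(z)$ be a cut-off between $D_{\rho/5}(a_i)$ and $D_{\rho/4}(a_i)$, obtained by scaling a fixed function. Let $\A$ be the union of the shells $\{|y|\leq1,\ \rho/5\leq|z-a_i|\leq\rho/4\}$. For $w\in S^q$ we write
\[
\chi w=\sum\chi_iw_i,\qquad \gamma=\d y\,\cdot\,,\qquad \Gamma_w=\gamma\Psi[\chi w].
\]
By \ref{C2} and \eqref{eq:explicit}, on $\{|y|\leq1\}$ the field $\DD\Psi[\chi w]$ has bounded norm and, up to $o(1)$, is supported in $\A$. Also $|\partial_yu|=o(1/\rho)$ on $\A$.

\begin{lemma}\label{lem:cluster}
Let $\Xi=(\phi,\lambda)$ be bounded, and let $p,p'$ be continuous probability densities supported in $(-1,1)$. Then
\begin{gather}
\|\Xi\|_\A\leq C\rho^{2/3}\|\Xi\|_1,\qquad\|\phi-u^\perp G\|_\A\leq\eps^{1/2}\|\Xi\|_1,\label{eq:shell}\\
|\la\Xi,(p-p')\Gamma_w\ra|\leq\big(C\|\DD\Xi\|+o(1)\big)|w|\quad\text{uniformly in }p,p'.\label{eq:conserved}
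\end{gather}
Moreover, for fixed $p$ we have $\la\Gamma_w,p\,\Gamma_w\ra\to2\pi\sum d_i^2|w_i|^2$.
\begin{proof}
On $\A$ we have $\int|x-x'|^{-2}|\omega|\,\d x'\leq C/\rho$ by \ref{K3}. For every $x'$ we have $\int_\A|x-x'|^{-2}\d x\leq C\rho$. So $\|\kk*(\omega\cdot\psi)\|_\A\leq C\|\lambda\|$ by Cauchy--Schwarz. The first bound in \eqref{eq:shell} now follows from Lemmas \ref{lem:lambda} and \ref{lem:BS}.

For the second, \eqref{eq:ground} gives $\||u|\lambda\|^2\leq2\|\sqrt\sigma\phi\|^2+2\eps^2N$. Apply this to $\Xi$ times a cut-off supported where \ref{C2} holds, and use \eqref{eq:phase}.

If $\xi$ is the compactly supported primitive of $p-p'$, then
\[
\la\Xi,\xi'\Gamma_w\ra=-\la\DD\Xi,\xi\Psi[\chi w]\ra-\la\Xi,\xi\DD\Psi[\chi w]\ra .
\]
The last term is $o(1)$ by \eqref{eq:shell}, which proves \eqref{eq:conserved}.

Finally, by Lemma \ref{lem:slice} and \ref{C3}, $T_{\chi_i^2}=\pi d_i^2L+o(L)$ on some slice. By \eqref{eq:flux} it varies by $o(L)$. Since $\int|\partial_yu|^2\leq C$, the last assertion follows.
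\end{proof}
\end{lemma}

Fix a smooth probability density $\zeta(y)$ supported in $(-t_0/2,t_0/2)$. Define the \emph{displacement} $v=v(\Xi)\in S^q$ of a bounded sequence by
\begin{equation}\label{eq:v}
\la\Xi,\zeta\Gamma_w\ra=-2\pi\sum d_i^2\operatorname{Re}\big(\overline{w_i}^{\,t}\gamma v_i\big)\qquad\text{for all }w\in S^q .
\end{equation}
Since $\gamma$ anticommutes with $\d_zu\,\cdot$, the right-hand side is the limit of $\la\Psi[\chi v],\zeta\Gamma_w\ra$.

\subsection{The interaction controls a displacement}

\begin{proposition}\label{prop:interaction}
If $\varkappa$ is small, there are a nonzero linear map $H\colon S^q\to S$ and a constant $C$ such that every bounded sequence $\Xi$ satisfies
\[
|Hv(\Xi)|\leq C\|\DD\Xi\|+o(1).
\]
\begin{proof}
{\bf Step 1} (Moving the first filament). Write $\partial_1=\partial_{z_1}$ and $j=ju$. On $\A$ set
\[
Z=-2\nabla\chi_1\cdot\nabla\partial_1u-(\Delta\chi_1)\partial_1u,\qquad \mathbf f=(\partial_1\chi_1)j-j_1\nabla\chi_1-(\nabla\chi_1\cdot j)\,\d z_1 .
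\]
We have $\dv j=0$ and $\nabla j_1+\partial_1j=2(u^\perp,\nabla\partial_1u)$. Hence $\dv\mathbf f=(u^\perp,Z)$.

Let $\varphi$ be the Newtonian potential $\Delta^{-1}\dv(\zeta\mathbf f)$, multiplied by a fixed cut-off between $B_2$ and $B_3$. By \ref{C2} and elliptic estimates,
\begin{equation}\label{eq:varphi}
|\nabla\varphi|\leq C\big(\rho+\dist(\cdot,\spt\zeta\mathbf f)\big)^{-2},\qquad\|\nabla\varphi\|\leq C .
\end{equation}
Also, $\|Z\|$ and $\||\d u|\nabla^2\varphi\|$ are bounded by a power of $L$. Define the $\R^2$-valued variation
\[
\phi_*=\zeta\chi_1\partial_1u+\varphi u^\perp .
\]
Since $\LL u^\perp=0$, we have $Q(\varphi u^\perp)\leq\|\nabla\varphi\|^2$. With \eqref{eq:comm} this gives $Q(\phi_*)\leq C$. Moreover, up to terms whose norm tends to zero,
\[
\LL\phi_*=-\zeta''\chi_1\partial_1u-2\nabla\varphi\cdot\nabla u^\perp-2\partial_1(\zeta'\chi_1\partial_yu)+\zeta\big(Z-u^\perp(u^\perp,Z)\big).
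\]

Pair this with the first component $\phi$ of a bounded sequence $\Psi$. The last term contributes $o(1)$ by \eqref{eq:shell}. So does the third, by \eqref{eq:momentum}, because $\|\zeta'\chi_1\partial_yu\|_Q\to0$ by \eqref{eq:comm}. For the second term we write
\[
2(\nabla\varphi\cdot\nabla u^\perp,\phi)=\iota_{\nabla\varphi}(\omega+\d b)\cdot\psi+2(\nabla\varphi\cdot\nabla u^\perp,\tilde\phi).
\]
The term with $\d b$ is $O(\eps L^C)$ after an integration by parts, since $|b|\leq C\eps\sqrt W|\d u|$. By Lemma \ref{lem:pointwise},
\[
|(\nabla u^\perp,\tilde\phi)|\leq|\d u||(u,\tilde\phi)|+C\eps^{-1}\sigma|\tilde\phi| .
\]
So the term with $\tilde\phi$ is $O(\eps^{1/2}L)$, by \eqref{eq:tilde} and $\int\sigma\leq C\eps$. We conclude that the $S$-valued pairing satisfies
\[
Q(\phi,\phi_*)=\F(\Psi)+o(1),\qquad\F(\Psi)\coloneqq-\frac1L\int\zeta''\chi_1(\partial_1u,\phi)+(\iota_{\nabla\varphi}\omega)\cdot\psi .
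\]
By stability and \eqref{eq:main},
\begin{equation}\label{eq:F1}
|\F(\Psi)|\leq C\|\DD\Psi\|+o(1)\qquad\text{for bounded }\Psi .
\end{equation}
On the other hand $|\nabla\varphi|\leq CL$. So Lemma \ref{lem:lambda} gives, for every $\Psi$ supported in a fixed ball,
\begin{equation}\label{eq:F2}
|\F(\Psi)|\leq C\|\phi\|+C\sqrt L\|\lambda\|\leq C\|\Psi\|+\eps^{1/5}\|\DD\Psi\| .
\end{equation}

\medskip

{\bf Step 2} (The interaction does not vanish). Let $Hv=\lim\F(\mathbf 1_{\{|y|<t_0\}}\Psi[\chi v])$. Dilate by $1/\rho$ about a point $(y,0)$. By \ref{C2}, $j$ subconverges to $j^\infty=\sum n_i\vartheta(z-b_i)$. Let $j^{(1)}$ be the part of this sum coming from the first tube. Then $\dv\mathbf f$ converges to $\Delta(j^{(1)}_1-\chi_1j_1^\infty)$, and the function in brackets is smooth and decays at infinity. Hence $\rho^2\nabla\varphi-\zeta(y)\nabla j_1^{(1)}\to0$ on the second tube, where
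\[
\nabla j_1^{(1)}=d_1\nabla\vartheta_1(a_2/\rho)+O(C_0\varkappa).
\]
The vector $\nabla\vartheta_1(a_2/\rho)$ has length one, and the flux of $\omega$ through the second tube is $2\pi d_2$. We sum over a partition of unity in $y$ at scale $\rho$. If only $v_2$ is nonzero, we obtain
\[
|Hv|\geq2\pi\big(|d_1d_2|-CC_0^2\varkappa\big)|v_2|\,\lim(L\rho^2)^{-1}.
\]
So $H\neq0$ for small $\varkappa$.

\medskip

{\bf Step 3} (Cutting along good slices). Let $\Xi$ be bounded and let $v=v(\Xi)$. Apply Lemma \ref{lem:slice} to $\Xi$ and to $\Psi[\beta s]$, and use \ref{C3} and $d_i\neq0$. We find $Y'\subset Y$ with $|Y\setminus Y'|\leq t_0/2$, and bounded $\bar v_i(y)\in S$, such that
\[
\int_{D_{\rho/4}(a_i)}\big|\Xi-\Psi[\bar v_i(y)]\big|^2\d z=o(L)\qquad\text{for }y\in Y' .
\]
In \eqref{eq:conserved}, take $p'=\zeta$ and let $p$ concentrate on $Y'$. Comparing with \eqref{eq:v}, we get $|\bar v_i(y)-v_i|\leq C\|\DD\Xi\|+o(1)$ for a.e.\ $y\in Y'$.

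Choose a Lipschitz function $\eta(y)$, equal to $1$ on $[-t_0,t_0]$ and to $0$ outside $(-1,1)$, with $|\eta'|\leq(2/t_0)\mathbf 1_{Y'}$. Put $\chi_*=\sum\chi_i$ and
\[
\Upsilon=\eta\,\big(\chi_*\Xi-\Psi[\chi v]\big),\qquad F=\eta\,\big(\d\chi_*\cdot\Xi-\DD\Psi[\chi v]\big).
\]
By the choice of $\eta$, we have $\|\DD\Upsilon-F\|\leq C\|\DD\Xi\|+o(1)$. Up to $o(1)$, the field $F$ is supported in $\A$. By \eqref{eq:shell} it has norm at most $C\rho^{-1/3}$, and by \eqref{eq:shell} again, $|\la F,\Psi\ra|\leq o(1)\|\Psi\|_1$ for $\Psi$ supported in $B_3$. Lemma \ref{lem:dual} and a fixed cut-off give $\Theta$ with $\|\Theta\|+\|\DD\Theta-F\|\to0$.

Thus $\Upsilon-\Theta$ is bounded, so \eqref{eq:F1} applies to it, while $\F(\Theta)\to0$ by \eqref{eq:F2}. Therefore
\[
|\F(\Upsilon)|\leq C\|\DD\Xi\|+o(1).
\]
By \eqref{eq:varphi} and \ref{C1}, $|\nabla\varphi|=o(L)$ on the part of $\V$ that lies outside the tubes or has $|y|\geq t_0$. Hence $\F(\Upsilon)=\F(\Xi)-Hv+o(1)$. We conclude by applying \eqref{eq:F1} to $\Xi$. The constants multiplying $\|\DD\Xi\|$ do not depend on $\Xi$ or on its support.
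\end{proof}
\end{proposition}

\subsection{No displacement can be controlled}

\begin{proposition}\label{prop:kink}
Let $w\in S^q$ and $M<\infty$. If every bounded sequence $\Xi$ satisfies $|\la\Xi,\zeta\Gamma_w\ra|\leq M\|\DD\Xi\|+o(1)$, then $w=0$.
\begin{proof}
Fix a small $\delta>0$ and put $p(y)=\delta^{-1}\zeta(y/\delta)$. By \eqref{eq:conserved}, the hypothesis holds with $p$ in place of $\zeta$, and with a constant $M'$ independent of $\delta$. Choose a cut-off $\beta$, equal to $1$ on $B_3$ and compactly supported in some $B_R$, with $|x||\nabla\beta|\leq\delta$. The hypothesis concerns all bounded sequences, so Lemma \ref{lem:dual} applies on $B_R$ to $F=p\,\Gamma_w$, with $a=M'+1$ and $a'=o(1)$. The sequence $\Psi=\beta\Theta$ is bounded, and
\[
\DD\Psi=p\,\Gamma_w+\d\beta\cdot\Theta+o(1).
\]
Since $\int y^2p^2\leq C\delta$ and $\rho\to0$, inequality \eqref{eq:conformal} gives
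\begin{equation}\label{eq:null}
Q(x\cdot\phi)\leq C\delta+o(1).
\end{equation}

Fix $\xi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and put $\phi'=\xi(y)\gamma\,\d u\cdot\chi w$. Since $\Psi[\xi\chi w]$ is bounded, $Q(\phi')\leq C$. Let $m=2\pi\sum d_i^2|w_i|^2$. By \eqref{eq:comm}, \eqref{eq:massless} and Lemma \ref{lem:cluster},
\[
Q(x\cdot\phi,\phi')=Q(\phi,x\cdot\phi')-2\la\D\phi,\phi'\ra+o(1)=Q(\phi,x\cdot\phi')-2m+o(1).
\]
We split $x\cdot\phi'=y\gamma\phi'+z\cdot\phi'$.

The first summand is the first component of $\Psi''=\Psi[y\xi\chi w]$. We have $N(\Psi'')\to0$ by \ref{K3} and \ref{C2}. Also $\DD\Psi''=(y\xi)'\Gamma_w+y\xi\DD\Psi[\chi w]$, and $\|\Gamma_w\|_\A\to0$. Polarising \eqref{eq:main}, we obtain
\[
Q(\phi,y\gamma\phi')=\la\DD\Psi,\DD\Psi''\ra+o(1)=m+o(1).
\]

For the second summand, note that $\sum_{j=1,2}e_j\cdot\d u\cdot e_j\cdot=-2\partial_yu\,\gamma$. So \eqref{eq:explicit} gives $\|\Psi[\xi\chi_i\,z\cdot s]\|_1\to0$ for constant $s$, and hence $Q(\xi\chi_i\,\d u\cdot z\cdot s)\to0$. For $|s|=1$, the component of this field along $s$ is $\xi\chi_i\,\d u(z)$. Since $z\cdot\d u\cdot s=2\,\d u(z)s-\d u\cdot z\cdot s$, we get $Q(z\cdot\phi')\to0$.

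Altogether $Q(x\cdot\phi,\phi')\to-m$. By stability and \eqref{eq:null}, $m^2\leq C\delta$. As $\delta$ is arbitrary, $w=0$.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Suppose that $\theta\notin\N$ for a sequence as in Lemma \ref{lem:reduction}. By \eqref{eq:v}, a nonzero real component of the map in Proposition \ref{prop:interaction} has the form $\la\Xi,\zeta\Gamma_w\ra$ with $w\neq0$. This contradicts Proposition \ref{prop:kink}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Call $p\in M$ \emph{exceptional} if, for every $r>0$, $u_k$ is unstable in $B_r(p)$ for all large $k$. By \eqref{eq:hyp} there are at most $I$ such points. Near any other point a subsequence is stable. Dilating it slowly enough about that point, we obtain an admissible sequence whose limit is any given tangent cone of $V$. The diffuse part disappears under these dilations. At $\|V\|$-almost every point the tangent cone is a line, and Theorem \ref{thm:flat} applies.
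\end{proof}

\section{Absence of junctions}\label{sec:junctions}

Stationarity says that the first moment of the directions at a vertex vanishes. As in \cite{BGH26}, we aim to show that all odd moments vanish. Here they are generated one at a time by multiplying by $x$.

\begin{theorem}\label{thm:cone}
Suppose that the limit of an admissible sequence is a finite sum of distinct rays $\ell_a=\R_+\tau_a$, with $|\tau_a|=1$ and densities $\theta_a$. Then the measure $\sum\theta_a\delta_{\tau_a}$ is invariant under $\tau\mapsto-\tau$.
\begin{proof}
For $\mathbf s=(s_a)$ with $s_a\in S$, let $\psi_{\mathbf s}$ be a $0$-homogeneous spinor field, smooth away from the origin and equal to $s_a$ near $\ell_a$. We say that $\mathbf s$ is \emph{transmitted} if there is a bounded sequence $\Psi'$ with
\[
\|\Psi'-\Psi[\psi_{\mathbf s}]\|_{B_1}+\|\DD\Psi'\|_{B_1}\to0 .
\]
Constant data are transmitted, by \eqref{eq:explicit}. By \ref{K4}, $\partial_{\tau_a}u\to0$ in norm near $\ell_a\setminus\{0\}$. So there $\tau_a\cdot$ anticommutes with $\d u\,\cdot$ up to $o(1)$. Pairing $\DD\Psi'$ with $\Psi[\beta s]$, for a radial cut-off $\beta$, we see that transmitted data satisfy
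\begin{equation}\label{eq:balance}
\sum\theta_a\,\tau_a\cdot s_a=0 .
\end{equation}

Fix a unit vector $n\in\R^3$, and let $c_a$ be its scalar product with $\tau_a$. We claim that if $\mathbf s$ is transmitted, then so is $\hat{\mathbf s}=(c_a\tau_a\cdot s_a)$. Granting this, we start from constant data and apply the claim an odd number $l$ of times. Then \eqref{eq:balance} gives $\sum\theta_ac_a^l=0$. As $n$ and $l$ are arbitrary, the theorem follows.

\medskip

To prove the claim, let $t(x)$ be $1$-homogeneous, smooth and positive away from the origin, and equal to the coordinate along $\tau_a$ near $\ell_a$. Given $\delta>0$, let $\eta=\eta(t)$ be a cut-off equal to $1$ near the origin, supported in $B_\delta$, with $|t\eta'|\leq\delta$. Put $\phi''=n\cdot\phi'$. Let $\Psi$ be any sequence supported in $B_3$ with $\|\Psi\|_1\leq1$, and consider
\[
J=Q(\eta x\cdot\phi,\phi'')-Q(\phi,\eta x\cdot\phi'').
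\]
By \eqref{eq:conformal} applied to $\eta\Psi$, we have $Q(\eta x\cdot\phi)\leq C\delta^2+o(1)$. Since $\|\phi''\|_{B_\delta}^2\leq C\delta+o(1)$, inequality \eqref{eq:IMS} gives $Q(\eta x\cdot\phi'')\leq C\delta+o(1)$. By stability,
\[
|J|\leq C\sqrt\delta+o(1).
\]

On the other hand, \eqref{eq:comm} and an integration by parts give
\[
J=-2\la\eta\D\phi,\phi''\ra+\big\la\phi,\,x\cdot\big((\Delta\eta)\phi''+2\nabla_{\nabla\eta}\phi''\big)\big\ra+o(1).
\]
By \eqref{eq:massless}, the first term is $O(\sqrt\delta)+o(1)$. The second is supported in a compact subset of $B_1\setminus\{0\}$. There $\DD\Psi[\psi_{\mathbf s}]\to0$, so by \eqref{eq:main} the difference $\phi'-\d u\cdot\psi_{\mathbf s}$ tends to zero locally in $\|\cdot\|_Q$. By \eqref{eq:momentum}, we may replace $\phi'$ with $\d u\cdot\psi_{\mathbf s}$.

The term with $\nabla_{\nabla\eta}$ then tends to zero, again by \eqref{eq:momentum}. Indeed, near $\ell_a$ it is a first order expression in $\partial_{\tau_a}u$, and away from the rays it is one in $\d u$. By \eqref{eq:comm}, both of these tend to zero locally in $\|\cdot\|_Q$. So, with cut-offs $\beta_a$ supported in small cones around $\ell_a$,
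\[
\Big|\sum_a\la\phi,\beta_a\,t\eta''\,\tau_a\cdot n\cdot\d u\cdot s_a\ra\Big|\leq C\sqrt\delta+o(1).
\]

For the Pauli matrices, $\tau_a\cdot n\cdot=c_a+\mathbf i\,\nu\cdot$, where $\nu\perp\tau_a$ and $\mathbf i$ is the complex structure of $S$. The part with $\nu$ is negligible. To see this, let $x_\nu$ be the linear function with gradient $\nu$, and put $\Psi_\nu=\Psi[\beta_at\eta''x_\nu\,\mathbf is_a]$. Since $x_\nu=0$ on $\ell_a$, we have $\|\Psi_\nu\|\to0$. By \eqref{eq:explicit}, the part with $\nu$ equals $\la\Psi,\DD\Psi_\nu\ra+o(1)=-\la\DD\Psi,\Psi_\nu\ra+o(1)=o(1)$.

Finally, set $\tilde\eta=1-\eta+t\eta'$. This function is bounded, vanishes near the origin, equals $1$ outside $B_\delta$, and satisfies $\tilde\eta'=t\eta''$. By \eqref{eq:explicit}, near $\ell_a$ we have
\[
\DD\Psi[\tilde\eta\psi_{\hat{\mathbf s}}]=(-t\eta''c_a\,\d u\cdot s_a,\,0)+o(1).
\]
We have therefore shown that $|\la\Psi,\DD\Psi[\tilde\eta\psi_{\hat{\mathbf s}}]\ra|\leq(C\sqrt\delta+o(1))\|\Psi\|_1$ for all $\Psi$ supported in $B_3$. Lemma \ref{lem:dual} gives $\Theta$ with
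\[
\|\Theta\|_{B_3}+\big\|\DD(\Psi[\tilde\eta\psi_{\hat{\mathbf s}}]-\Theta)\big\|_{B_3}\leq C\sqrt\delta+o(1).
\]
Cutting off $\Psi[\tilde\eta\psi_{\hat{\mathbf s}}]-\Theta$ outside $B_2$ and letting $\delta\to0$ diagonally, we see that $\hat{\mathbf s}$ is transmitted.
\end{proof}
\end{theorem}

\begin{proof}[Proof of Theorem B]
By \cite{AA76}, a stationary integral $1$-varifold is locally a finite sum of geodesic segments with integer multiplicities. By Theorem A this applies to $V$. At a vertex that is not exceptional, the tangent cone is the limit of an admissible sequence. By Theorem \ref{thm:cone}, the segments leaving the vertex come in opposite pairs of equal multiplicity, and each pair forms a smooth geodesic. If $M$ is closed and $I=0$, straight continuation is a permutation of the finitely many oriented edges. Its cycles are closed geodesics.
\end{proof}

\begin{proof}[Proof of Corollary C]
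Let $f(R)=E_1(u;B_R)/(\pi R\log R)$. By the monotonicity formula, $f(R)\log R$ is nondecreasing. Suppose that $R_k\to\infty$ and $f(tR_k)\to c$ for all $t\geq1$. The limit $V$ of the maps $u(R_k\,\cdot)$ then satisfies $\|V\|(B_t)=ct$ for $t>1$, so it is a cone outside $B_1$. By Theorem A, $c$ is an integer. If $u$ is stable, $V$ is a sum of lines by Theorem B, and $c$ is even.

It remains to show that $f$ converges. If not, pick $\liminf f<c'<c<\limsup f$ with $c$ not an integer. There are $R_k<R_k'$ tending to infinity such that $f(R_k)=c$, $f(R_k')=c'$ and $f\leq c$ on $[R_k,R_k']$. Monotonicity gives $R_k'/R_k\to\infty$ and $f(tR_k)\to c$ for all $t\geq1$. This contradicts the first paragraph.
\end{proof}

\end{document}
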